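\documentclass[12pt,reqno]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[left=2.55cm,right=2.55cm,bottom=2.8cm,top=2.8cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]

\DeclareMathOperator{\ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\dv}{div}
\newcommand{\cN}{\mathcal N}
\newcommand{\cL}{\mathcal L}
\newcommand{\ep}{\varepsilon}

\allowdisplaybreaks
\numberwithin{equation}{section}

\begin{document}

\title{Distances under the Ricci flow at the first singular time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that on every closed three-dimensional Ricci flow the distance functions satisfy $d_t\le C d_s\sqrt{\log(2+1/d_s)}$ for $s\le t$, up to the first singular time, and that they converge uniformly at that time. Hence the Gromov-Hausdorff limit is a topological quotient of the manifold. The same holds, with exponent $(n-1)/4$ on the logarithm, for $n$-manifolds with positive isotropic curvature and no nontrivial incompressible space forms. The modulus of continuity is optimal in every dimension.
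\end{abstract}

\maketitle

\section{Introduction}

Since the work of Hamilton (\cite{H1}), the Ricci flow has been understood mainly through its singularities. In dimension three, Perelman (\cite{P}) showed that the regions of large curvature are modeled on ancient $\kappa$-solutions, and Brendle (\cite{B2}) proved that the noncompact models are the round cylinder, its quotients and the Bryant soliton. A parallel theory for positive isotropic curvature was developed in \cite{H3,CZ,B1,BN}, and was recently completed in all dimensions by Brendle and Tsiamis (\cite{BT}). These results describe the flow at the scale of its curvature, and up to diffeomorphisms.

The distance distortion problem, which goes back to \cite[\S 17]{H2} and \cite[\S 8]{P}, concerns fixed points of the manifold instead. Does the distance between two points have a limit at the singular time? Can nearby points be torn apart, or is the limit space a continuous image of the manifold? When the scalar curvature is bounded, the distances converge uniformly by Bamler and Zhang (\cite{BZ}), see also Simon (\cite{Si}). For the K\"ahler-Ricci flow, H\"older bounds of the evolving distance by the initial one were obtained for blow-downs in \cite{SW,G}, and in greater generality in \cite{JS}. For three-dimensional flows, Perelman's bounded diameter conjecture was proved by Gianniotis (\cite{Gi}) in the Type I case and by Fang and Li (\cite{FL}) in general. Li (\cite{L}) then showed that the time slices have a unique Gromov-Hausdorff limit, and extended his arguments to positive isotropic curvature. His approximating maps are built from centers of conjugate heat kernels, so they do not follow the points of the manifold. To our knowledge the questions above have remained open even in dimension three. In this paper we answer them for the flows just mentioned, and find the optimal modulus of continuity.

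\smallskip

Let $M$ be a closed connected manifold of dimension $n\ge3$, and let $g(t)$ solve
\begin{equation}\label{eqn:RF}
\left\{\begin{aligned}
&\frac{\partial g}{\partial t}=-2\ric(g),\\
&g(0)=g_0,
\end{aligned}\right.
\end{equation}
on a maximal interval $[0,T)$ with $T<\infty$. We assume throughout that either $n=3$, or $n\ge4$, $g_0$ has positive isotropic curvature and $M$ contains no nontrivial incompressible $(n-1)$-dimensional space forms. We write $d_t$ for the distance function of $g(t)$, and set
$$\mu(r)=r\Big(\log\big(2+\tfrac1r\big)\Big)^{\frac{n-1}{4}},\qquad \mu(0)=0.$$

\begin{theorem}\label{thm:main}
For a flow as above, the following hold.
\begin{enumerate}[label=(\arabic*)]
\item\label{item 1} There is a constant $C=C(M,g_0)$ such that
$$d_t(x,y)\le C\mu\big(d_s(x,y)\big),\quad\forall\, x,y\in M,\ \ 0\le s\le t<T.$$

\item\label{item 2} As $t\to T^-$, the functions $d_t$ converge uniformly on $M\times M$ to a pseudo-distance $d_T$.

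\smallskip

\item\label{item 3} The Gromov-Hausdorff limit of $(M,d_t)$ is $(Z,d_T)$, where $Z=M/\{d_T=0\}$, and its topology is the quotient topology. The projection $\pi:(M,d_0)\to(Z,d_T)$ has connected fibers and modulus of continuity $C\mu$. In particular it is H\"older continuous with every exponent less than one.

\smallskip

\item\label{item 4} Every smooth solution $\Phi$ of $\partial_t\Phi=\Delta_{g(t)}\Phi$ on $M\times[t_0,T)$ converges uniformly as $t\to T^-$. Consequently, for each $x\in M$ and $s<T$, the conjugate heat kernel measures $\nu_{x,t;s}$ converge weakly as $t\to T^-$, and the limit depends continuously on $x$.
\end{enumerate}
Moreover, $\mu$ is optimal: for every $n\ge3$ there are such a flow, a constant $c>0$ and points $y_t\ne x_0$ with $y_t\to x_0$ as $t\to T^-$, for which $d_t(x_0,y_t)\ge c\,\mu(d_0(x_0,y_t))$.
\end{theorem}

No symmetry or Type I condition is assumed. The theorem contains the diameter bound and the existence of the Gromov-Hausdorff limit. These two statements are due to \cite{FL,L}, although our proof does not use them. Conjugate heat kernels based at a singular time are usually defined along subsequences (see e.g. \cite{MM}), and item \ref{item 4} shows that for a fixed base point no subsequence is needed. When $n=3$ the constant in item \ref{item 1} is an a priori one, see Remark \ref{rem:apriori}. We make no claim about arbitrary flows in dimension $n\ge4$.

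\smallskip

The difficulty is that a pinching neck stretches its axis by an unbounded factor, and a thin neck may be very long compared with its radius. So item \ref{item 1} cannot be obtained by integrating a lower bound for the Ricci curvature. We construct instead a conformal metric $\hat g=e^{-2f}g$ and a vector field $X$ with $(\partial_t+\cL_X)\hat g\le C\hat g$. On the thinnest necks $X$ is the mean curvature vector of the cross sections. It cancels the stretching to first order, and it displaces each point only by a small total amount. The quadratic error is absorbed by $f$, because the ratio of the least Ricci eigenvalue to the scalar curvature satisfies a Riccati equation at each fixed point of a neck, up to terms of higher order. We derive this equation from the Neck Improvement Theorem of \cite{B2,BN}. For rotationally symmetric neckpinches it agrees with the asymptotics of Angenent and Knopf (\cite{AK}).

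\section{Preliminaries}

We put $m=n-1$ and $k=n-2$. Let $R$ be the scalar curvature and $\lambda$ the least eigenvalue of $\ric$. Where $R>0$ we define
$$\tau=\log R,\qquad q=\lambda/R,$$
and elsewhere we set $\tau=-\infty$. Time derivatives are always taken at a fixed point of $M$. The first lemma collects known results.

\begin{lemma}\label{lemma models}
We have $|\Rm|\le C(1+R_+)$. Moreover, either $\ric>0$ from some time on, or the flow has the following property.
\begin{enumerate}
\item[{\rm(N)}] Whenever $R(x_i,t_i)\to\infty$, the flows rescaled by $R(x_i,t_i)$ and based at $(x_i,t_i)$ subconverge smoothly, on the time interval $(-\infty,0]$, to the Bryant soliton or to a quotient of the round shrinking cylinder $S^m\times\mathbb R$.
\end{enumerate}
\end{lemma}

Indeed, the curvature bound and the subconvergence to $\kappa$-solutions are the pinching and canonical neighborhood theorems. See \cite{H2,I} and \cite[Theorem 12.1]{P} for $n=3$, \cite{H3,CZ} for $n=4$, and \cite[Corollary 1.3, Theorem 7.2]{B1} for $n\ge12$. The restriction $n\ge12$ comes from the pinching estimate, which is extended to $n\ge5$ in \cite{BT}. The noncompact $\kappa$-solutions are those listed in (N), by \cite{B2,BN}. A compact one has positive sectional curvature if $n=3$ and is strictly PIC2 if $n\ge4$, by the strong maximum principle. These conditions are open, imply $\ric>0$, and are preserved by the flow (\cite{H1,BS}).

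\smallskip

\emph{Until the proof of Theorem \ref{thm:main} we assume that {\rm(N)} holds.} It implies that
\begin{equation}\label{eqn:deriv}
|\nabla R^{-1/2}|+|\partial_tR^{-1}|\le C\quad\text{where $R$ is large.}
\end{equation}
On the cylinder $q=0$. On the Bryant soliton $q>0$, and $q\to0$ exactly at infinity, where the soliton is asymptotically cylindrical. Hence $q\ge-o(1)$ as $R\to\infty$, and points with $R$ large and $q$ small lie on necks. If the model is a nontrivial quotient of the cylinder, we always pass to the universal cover of the neck. The choice of neck is irrelevant here: a local isometry between two necks maps the leaves of Hamilton's CMC foliation (\cite{H3}) diffeomorphically onto leaves, and so is injective.

\smallskip

We recall some notions from \cite[\S 8]{B2} and \cite[\S 4]{BN}. Rescale so that $R(x,t)=1$. The point $(x,t)$ is the center of an \emph{evolving $\ep$-neck} if its backward parabolic neighborhood of size $\ep^{-1}$ is $\ep$-close in $C^{[1/\ep]}$ to a shrinking cylinder. The center of a sufficiently fine neck is \emph{$\ep$-symmetric} if there are time-independent vector fields $U_j$, $1\le j\le\binom n2$, on a backward parabolic neighborhood of a fixed large size, such that
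$$\sum_j\sum_{l=0}^2|\nabla^l(\cL_{U_j}g)|^2\le\ep^2,$$
and such that on every CMC leaf $\Sigma$ in this neighborhood, with unit normal $\nu$,
$$\sum_j\langle U_j,\nu\rangle^2\le\ep^2,\qquad \sum_{i,j}\Big|\delta_{ij}-|\Sigma|^{-\frac{n+1}{n-1}}\int_\Sigma\langle U_i,U_j\rangle\Big|^2\le\ep^2.$$
(For $n\ge4$, \cite{BN} normalizes $R(x,t)$ to another dimensional constant, which makes no difference below.) Let $\sigma(x,t)$ be the infimum of such $\ep$. The next statement is local, so it applies on the covers above.

\begin{lemma}[Neck Improvement, {\cite[Theorem 8.6]{B2}, \cite[Theorem 4.8]{BN}}]\label{lemma NIT}
There are $L=L(n)$ and $\ep_1=\ep_1(n)>0$ with the following property. Let $(x,t)$ be the center of an evolving $\ep_1$-neck with $R(x,t)=r^{-2}$. If every point of $B_{g(t)}(x,Lr)\times[t-Lr^2,t)$ is $\ep$-symmetric, where $\ep\le\ep_1$, then $(x,t)$ is $\frac\ep2$-symmetric.
\end{lemma}

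We are free to decrease $\ep_1$. For $\delta_0$ small and $R_0$ large, every point of
$$\cN=\{(x,t):\ R\ge R_0,\ q\le\delta_0\}$$
is the center of an evolving $\ep_1$-neck and satisfies $\sigma\le\ep_1/2$, as one sees by using the rotation fields of the cylinder.

\subsection{The radius function of a neck}
Near $\cN$ the eigenvalue $\lambda$ is simple. Let $e$ be a unit eigenvector field, and define
\begin{equation}\label{eqn:def}
u^{-2}=\frac{R-2\lambda}{mk}+\Big(\frac{\dv e}{m}\Big)^2,\qquad v=\frac{u\dv e}{m},\qquad a=-\frac{u^2\lambda}{m},\qquad b=a+v^2.
\end{equation}
We also write $D=u\nabla_e$ and $Y=\nabla_eb$. The sign of $e$ will play no role. By definition
\begin{equation}\label{eqn:G}
u^2R=mG,\qquad q=-a/G,\qquad\text{where } G=k(1-v^2)-2a.
\end{equation}
Since $v$ and $a$ are small on $\cN$, $u^{-2}$ is comparable to $R$ and $|a|$ is comparable to $|q|$.

For a warped product $d\ell^2+u(\ell)^2g_{S^m}$ with $e=\partial_\ell$, formula \eqref{eqn:def} returns the radius $u$, together with $v=u_\ell$, $a=uu_{\ell\ell}$ and $b=(u^2/2)_{\ell\ell}$. The last quantity also appears in the study of ancient ovals (\cite{ABDS}). For warped products the Ricci flow reads
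$$u\,\partial_tu=a-k(1-v^2),\qquad[\partial_t,\partial_\ell]=-mau^{-2}\partial_\ell.$$
Differentiating in $\ell$ and using $Da=Db-2va$, we obtain
\begin{equation}\label{eqn:warped}
\begin{aligned}
\partial_tv&=v_{\ell\ell}+(k-1)u^{-1}vv_\ell+ku^{-2}(1-v^2)v,\\
\partial_t(uv)&=(uv)_{\ell\ell}+(k-3)au^{-2}\,(uv),\\
\partial_tb&=b_{\ell\ell}+(k-3)u^{-1}vb_\ell-4u^{-2}\big(a^2+(k-2)v^2a\big).
\end{aligned}
\end{equation}
Such identities survive on a general neck, with errors controlled by $\sigma$.

\begin{lemma}\label{lemma identities}
Put $E=\sigma^{1/6}$. On $\cN$ the following hold with errors $O(E)$:
\begin{equation}\label{eqn:space}
\begin{gathered}
\nabla u=ve,\qquad u\nabla e=v(g-e\otimes e),\qquad u\nabla v=ae,\\
u\nabla b=(Db)e,\qquad u^2\nabla Y=(D^2b-vDb)e,
\end{gathered}
\end{equation}
\begin{equation}\label{eqn:time}
\begin{aligned}
u\,\partial_tu&=a-k(1-v^2),\\
u^2\partial_tv&=Db+(k-4)va+k(1-v^2)v,\\
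u^2\partial_tb&=D^2b+(k-4)vDb-4a^2-4(k-2)v^2a.
\end{aligned}
\end{equation}
Furthermore,
\begin{equation}\label{eqn:Y}
u^3|(\partial_t-\Delta)Y|\le C(|a|+|v|)(|Db|+|D^2b|)+C(|a|+|v|)^3+CE.
\end{equation}
\end{lemma}

\begin{proof}
For warped products these statements hold with $E=0$. To get \eqref{eqn:Y} in that case, differentiate the last line of \eqref{eqn:warped} and use $\Delta=\partial_\ell^2+mu^{-1}v\partial_\ell$. After time derivatives are eliminated by \eqref{eqn:RF}, each tensor above is a universal smooth function of the $6$-jet of $g(t)$. So we fix a point $p$ of $\cN$, rescale to $R(p)=1$, and take $\ep\in(\sigma(p),\ep_1]$. It is enough to find a warped product $\bar g$ near $p$ with $|g-\bar g|_{C^6}\le C\ep^{1/6}$.

Write the CMC leaves as the level sets of a function $z$ which is $C^{20}$-close to the axial coordinate. The identity $\nabla^2U=\Rm*\,U+\nabla\cL_Ug$ (in schematic form) and the normalization on $\Sigma$ bound the $U_j$ in $C^3$. By Arzel\`a-Ascoli they are $C^2$-close to a normalized basis of rotation fields, if $\ep_1$ is small. Let $U$ be a linear combination of the $U_j$ with bounded coefficients. On a ball of fixed size about $p$ we have $Uz=O(\ep)$, so $|Uz|_{C^2}\le C\ep'$ by interpolation, where $\ep'=\ep^{1/3}$. Hence the Lie derivatives along $U$ of $g$, $dz$, $\nabla^2z$ and $\Rm$ are $O(\ep')$.

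At any point $p'$ of this ball, send $U$ to the tangential part of $U(p')$ and the $\mathfrak{so}(\nu^\perp)$-part of $\nabla U(p')$. As on the cylinder, this is an isomorphism onto $\nu^\perp\oplus\mathfrak{so}(\nu^\perp)$ with bounded inverse. If the first component vanishes, then $U(p')=O(\ep)$, and the bounds for $\cL_Ug$ and $\cL_Udz$ place $\nabla U(p')$ within $O(\ep')$ of $\mathfrak{so}(\nu^\perp)$. Thus $\nabla^2z$ and $\Rm$ are $SO(\nu^\perp)$-invariant at $p'$ up to $O(\ep')$. With this error, the leaves are therefore umbilic and their sectional curvature is independent of the plane. The $U_j$ span $\nu^\perp$ up to $O(\ep)$. So $|\nabla z|$, the mean curvature and the scalar curvature of the leaves are constant along each leaf up to $O(\ep')$.

Take normal coordinates on the leaf through $p$, and extend them along the gradient lines of $z$. Then $g=|\nabla z|^{-2}dz^2+g_z$. The Jacobi equation shows that $g_{z(p)}$ is within $O(\ep')$ of a round metric. We also have $|\nabla z|^{-2}=c_1(z)+O(\ep')$ and $\partial_zg_z=c_2(z)g_z+O(\ep')$, where $c_1,c_2$ are read off along the gradient line through $p$. Integrating in $z$ gives a warped product $\bar g$ with $|g-\bar g|_{C^0}\le C\ep'$ on a ball of fixed size. Both metrics are bounded in $C^{12}$ in these coordinates, and interpolation gives the bound in $C^6$.
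\end{proof}

Finally we need the end of the Bryant soliton. There $v^2=cu^{-2}+O(u^{-4})$ with $c>0$, and the expansion may be differentiated in $u$ (\cite{Br}, see also \cite{ACK}). Since $a=\frac12u\,\partial_u(v^2)$ and $D=vu\,\partial_u$, we get
\begin{equation}\label{eqn:Bryant}
q=v^2/k+O(v^4),\qquad |Db|+|D^2b|+u|\nabla q|\le C|v|^3.
\end{equation}
We decrease $\delta_0$ so that $|Db|+|D^2b|\le\frac12|v|^{5/2}$ on the part $\{q\le\delta_0\}$ of the soliton.

\section{The proof of the main theorem}

We begin with the key estimate. It says that the asymmetry of a neck and the derivatives of $b$ are of higher order.

\begin{lemma}\label{lemma key}
There are $\gamma\in(0,\frac15]$ and $C>0$ such that on $\cN$
$$E\le CN^3,\qquad|Db|+|D^2b|\le CN^{5/2},\qquad\text{where }N=|q|+|v|+R^{-\gamma/2}.$$
\end{lemma}

\begin{proof}
Choose $\gamma$ small and $K$ large so that
\begin{equation}\label{eqn:K}
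\big((1+2L)^{\gamma/2}+L/K\big)^{18}<3/2.
\end{equation}
For $\Lambda>0$ put
$$N_\Lambda=\big(v^2+K^2b^2+\Lambda^2u^{2\gamma}\big)^{1/2},\qquad\Theta_\Lambda=\max\Big\{\frac{\sigma}{N_\Lambda^{18}},\ \frac{|Db|+|D^2b|}{N_\Lambda^{5/2}}\Big\}.$$
It suffices to find $\Lambda$ with $\Theta_\Lambda\le1$ on $\cN$. The numerators are bounded on $\cN$, and $u$ is bounded below for $t\le t'<T$. So the infimum $\Lambda(t')$ of those $\Lambda$ for which $\Theta_\Lambda\le1$ on $\cN\cap\{t\le t'\}$ is finite. Suppose that $\Lambda_i=\Lambda(t_i')\to\infty$. Since $N_{\theta\Lambda}\ge\theta N_\Lambda$ for $\theta<1$, the minimality of $\Lambda_i$ gives points $(x_i,t_i)\in\cN$ with
\begin{equation}\label{eqn:pick}
\Theta_{\Lambda_i}(x_i,t_i)\ge\tfrac9{10},\qquad\Theta_{\Lambda_i}\le1\ \text{ on }\cN\cap\{t\le t_i\}.
\end{equation}
Write $N_i=N_{\Lambda_i}$, $w_i=\Lambda_iu^\gamma$ and $\rho_i=N_i(x_i,t_i)$. By \eqref{eqn:pick} the $\rho_i$ are bounded, so $R(x_i,t_i)\to\infty$. We pass to a limit as in (N). If it were the Bryant soliton, then $\sigma(x_i,t_i)\to0$ while $|v|(x_i,t_i)$ has a positive limit. Our choice of $\delta_0$ would give $\limsup\Theta_{\Lambda_i}(x_i,t_i)\le\frac12$, which is false. So the limit is cylindrical. Both numerators then tend to zero, and hence $\rho_i\to0$.

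Rescale and shift time so that $u(x_i,t_i)=1$ and $t_i=0$, keeping the values of the functions $w_i$ and $N_i$. The lifted flows converge to $dz^2+\bar u(t)^2g_{S^m}$, where $\bar u=\sqrt{1-2kt}$, with $e\to\partial_z$ and base point in $\{z=0\}$. Every compact subset of the limit spacetime corresponds to a subset of $\cN$ for large $i$, and $N_i\to0$ uniformly on it. Until the end of this proof, constants may depend on the compact subset. By \eqref{eqn:pick} we have $E\le N_i^3$ and $|Db|+|D^2b|\le N_i^{5/2}$. Lemma \ref{lemma identities} then gives $|\nabla N_i|+|\partial_tN_i|\le CN_i$, so $N_i\le C\rho_i$. It also gives
$$|\nabla b|+|\partial_tb|+|\nabla(uv)-be|+|\partial_t(uv)|\le C\rho_i^2.$$
Along a subsequence we therefore have, locally uniformly,
$$b/\rho_i\to\beta,\qquad uv/\rho_i\to\alpha+\beta z,\qquad w_i/\rho_i\to\kappa\bar u^\gamma,$$
for constants with $\alpha^2+K^2\beta^2+\kappa^2=1$. Since $\bar u\ge1$, it follows that
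\begin{equation}\label{eqn:growth}
\lim_{i\to\infty}\frac{N_i}{\rho_i}\le\bar u^\gamma+\frac{|z|}{K\bar u}.
\end{equation}
We now estimate the two terms of $\Theta_{\Lambda_i}$ at the base point.

\medskip

\noindent$\bullet$ {\bf The asymmetry.} In the limit, the neighborhood in Lemma \ref{lemma NIT} is contained in $\{|z|\le L,\ \bar u^2\le1+2L\}$. By \eqref{eqn:K} and \eqref{eqn:growth} we have $\sigma\le N_i^{18}<\frac32\rho_i^{18}$ on it for large $i$. Hence $\sigma\le\frac34\rho_i^{18}$ at the base point.

\medskip

\noindent$\bullet$ {\bf The derivatives of $b$.} The functions $Y_i=\rho_i^{-5/2}Y$ are locally bounded, and $|(\partial_t-\Delta)Y_i|\le C\rho_i^{1/2}$ by \eqref{eqn:Y}. By interior $W^{2,1}_p$ estimates, a subsequence of the $Y_i$ converges together with its spatial gradients, locally uniformly up to $t=0$. The limit $\bar Y$ solves the heat equation on the shrinking cylinder, and it is constant on the spheres by \eqref{eqn:space}. Thus
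$$\partial_t\bar Y=\partial_z^2\bar Y,\qquad|\bar Y|\le\bar u^{-1}\big(\bar u^\gamma+|z|/\bar u\big)^{5/2}\quad\text{on }\mathbb R\times(-\infty,0].$$
The growth in $z$ is polynomial, so $\bar Y(z,t)$ is the convolution of $\bar Y(\cdot,t')$ with the heat kernel, for any $t'<t$. For fixed $(z,t)$ this gives $|\bar Y(z,t)|\le C\bar u(t')^{5\gamma/2-1}$, which tends to zero as $t'\to-\infty$. So $\bar Y=0$, and $|Db|+|D^2b|=o(\rho_i^{5/2})$ at the base point.

\medskip

The two bounds contradict the first inequality in \eqref{eqn:pick}.
\end{proof}

The Riccati equation for $q$ follows at once. Let $H=-(\dv e)e=-mu^{-1}ve$. This vector field does not depend on the sign of $e$, and on a warped product it is the mean curvature vector of the spheres.

\begin{lemma}\label{lemma ODE}
On $\cN$ we have
\begin{gather}
u^2\partial_tq=4kq^2+2v^2+O(N^{5/2}),\qquad u^2\partial_t\tau=2k+O(N),\label{eqn:ODE}\\
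u|\nabla q|\le CN^2,\qquad u|\nabla\tau|\le CN,\qquad u^2|\nabla H-\lambda\,e\otimes e|\le CN^2.\label{eqn:grad}
\end{gather}
\end{lemma}

\begin{proof}
By Lemmas \ref{lemma identities} and \ref{lemma key},
$$u\,\partial_tu=-k+O(N),\qquad u^2\partial_tv=kv+O(N^2),\qquad u^2\partial_tb=-4a^2+O(N^{5/2}).$$
Since $a=b-v^2$, we get $u^2\partial_ta=-4a^2-2kv^2+O(N^{5/2})$ and $u|\nabla a|\le CN^2$. The function $G$ in \eqref{eqn:G} then satisfies $G=k+O(N)$ and $u^2|\partial_tG|+u|\nabla G|\le CN^2$. This gives the statements about $q=-a/G$ and $\tau=\log(mGu^{-2})$. Finally \eqref{eqn:space} gives $u^2\nabla H=-ma\,e\otimes e+O(N^2)$, and $-ma=u^2\lambda$.
\end{proof}

By (N), the function $N$ is as small as we like on $\{q\le\delta_1\}$, provided $\delta_1$ is small and $\tau$ is large. Note also that $u^2|\nabla_Hq|\le CN^3$. So we can fix $\delta_1\in(0,\delta_0)$ such that
\begin{equation}\label{eqn:mono}
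u^2\big(\partial_tq-|\nabla_Hq|\big)\ge q^2+v^2-CR^{-\gamma},\qquad u^2\partial_t\tau\ge k,
\end{equation}
wherever $q\le\delta_1$ and $\tau$ is large. We draw two conclusions along the curves $t\mapsto(x,t)$. The first is a form of the backward stability of necks of Kleiner and Lott (\cite{KL}).

\begin{lemma}\label{lemma worldline}
Let $\delta\in(0,\delta_1]$, and let $\tau_1$ be large depending on $\delta$. Suppose $\tau(x,\cdot)\ge\tau_1-1$ on a time interval $I$. Then $J=\{t\in I:q(x,t)\le\delta/2\}$ is empty or an initial subinterval of $I$, and for every $\tau_2$
$$\int_{J\cap\{\tau(x,\cdot)\ge\tau_2\}}\sqrt{R(x,t)}\,dt\le Ce^{-\tau_2/2},$$
where $C$ depends only on $n$.
\end{lemma}

\begin{proof}
By \eqref{eqn:mono}, $\partial_tq>0$ whenever $q=\delta/2$, which proves the first claim. On $J$ we have $R\le C\partial_t\tau$. So $\tau$ is increasing there, and $\sqrt R\le Ce^{-\tau/2}\partial_t\tau$.
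\end{proof}

The second is a pinching estimate of Hamilton-Ivey type (\cite{H2,I}). We need its error term to be integrable in $\tau$.

\begin{lemma}\label{lemma pinching}
Wherever $\tau$ is large, $q\ge-\frac1{2\tau}-C\tau^{-5/4}$.
\end{lemma}

\begin{proof}
Let $\phi(r)=\frac1{2r}+r^{-5/4}$, so that $4\phi^2+2\phi'\ge\frac32r^{-9/4}$. Put $r=\tau-\tau_*$ with $\tau_*\ge0$. At a point where $q=-\phi(r)$ and $r$ is large, \eqref{eqn:ODE} gives
\begin{align*}
u^2\partial_t\big(q+\phi(r)\big)&\ge4k\phi^2+2k\phi'+2v^2-CN^{5/2}-Cr^{-2}N\\
&\ge\tfrac32k\,r^{-9/4}-Cr^{-5/2}.
\end{align*}
Here we used $N\le\phi+|v|+e^{-\gamma r/2}$ and the smallness of $v$. The right side is positive for $r\ge r_0$, with $r_0$ independent of $\tau_*$. Now take $\tau_*$ so large that the set $\{r\ge r_0\}$ misses $t=0$, and $q>-\phi(r_0)$ on this set. Along each curve $t\mapsto(x,t)$, the function $q+\phi(r)$ is positive when the curve enters $\{r\ge r_0\}$, and it cannot have a first zero while the curve stays there. So $q>-\phi(\tau-\tau_*)$ for $r\ge r_0$.
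\end{proof}

We can now prove the distance estimate. The parameter $\tau_2$ marks the curvature above which we use the vector field $H$.

\begin{lemma}\label{lemma distance}
For every $\eta\in(0,1)$ there are $\tau_1\ge\eta^{-1}$ and $B>0$ such that
\begin{equation}\label{eqn:distance}
d_t(x,y)\le e^{\eta+B(t-s)}\Big(\frac{\tau_2}{\tau_1}\Big)^{m/4}\big(d_s(x,y)+e^{-\tau_2/3}\big)
\end{equation}
for all $\tau_2\ge\tau_1$, $x,y\in M$ and $0\le s\le t<T$.
\end{lemma}

\begin{proof}
We will choose $A$ large, then $\delta\in(0,\delta_1]$ small, and then $\tau_1$ large. In this proof $C$ is independent of $A,\delta,\tau_1,\tau_2$, while $C_1$ may depend on the first three but not on $\tau_2$.

Fix a smooth nondecreasing function $\xi$ with $\xi=0$ on $(-\infty,0]$ and $\xi=1$ on $[1,\infty)$. Define
$$Q(q)=\int_0^q\xi\Big(2-\frac{2r}\delta\Big)dr,\qquad\Psi(\tau)=\int_{\tau_1}^\tau\Big(\frac m{4r}\big(1-\xi(r-\tau_2)\big)+r^{-9/8}\Big)dr.$$
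Thus $Q(q)=q$ for $q\le\delta/2$, and $Q$ is constant for $q\ge\delta$. With $\zeta=\xi(\tau-\tau_2)$ and $\psi=\zeta\cdot\xi(2-4q/\delta)$, we set
$$f=\xi(\tau-\tau_1+1)\big(AQ(q)+\Psi(\tau)\big),\qquad\hat g=e^{-2f}g,\qquad X=\psi H.$$
These are smooth on $M\times[0,T)$, because $q$ and $H$ are smooth near $\cN$. We have $(\partial_t+\cL_X)\hat g=2e^{-2f}S$, where
$$S=-\ric+\tfrac12\cL_Xg-(\partial_tf+Xf)\,g.$$
We claim that $S\le C_1g$.

\medskip

\noindent$\bullet$ {\bf Case 1:} $\tau\le\tau_1$. Here $X=0$, the curvature is bounded, and $f$ does not depend on $\tau_2$. Also $|\partial_tf|\le C_1$ by \eqref{eqn:deriv} and \eqref{eqn:ODE}. So $S\le C_1g$.

\medskip

\noindent$\bullet$ {\bf Case 2:} $\tau\ge\tau_1$ and $q\ge\delta/2$. Again $X=0$. We have $\partial_tQ(q)\ge0$ by \eqref{eqn:mono}, and $|\partial_t\Psi(\tau)|\le CR/\tau$ by \eqref{eqn:deriv}. Hence $S\le(-\frac\delta2+\frac C\tau)Rg\le0$.

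\medskip

\noindent$\bullet$ {\bf Case 3:} $\tau\ge\tau_1$ and $q\le\delta/2$. For $\tau_1$ large, points with $\delta/4\le q\le\delta/2$ are modeled on the Bryant soliton. By \eqref{eqn:Bryant} they satisfy $u|\nabla q|\le C\delta|v|$. So $u|\nabla\psi|\le CN$, and \eqref{eqn:grad} gives
$$\tfrac12\cL_Xg=\psi\lambda\,e\otimes e+O(N^2u^{-2}).$$
Since $\ric>0$ on $e^\perp$, we have $-\ric+\psi\lambda\,e\otimes e\le(1-\psi)\max(-\lambda,0)\,g$. Where $\lambda<0$, we have $\psi=\zeta$, and $u^2R\le mk$ by \eqref{eqn:G}. Lemma \ref{lemma pinching} now yields
$$u^2\big(-\ric+\tfrac12\cL_Xg\big)\le\Big((1-\zeta)\frac{mk}{2\tau}+C\tau^{-5/4}+CN^2\Big)g.$$
On the other hand, by Lemma \ref{lemma ODE} and the bound $0\le\Psi'\le C/\tau$,
$$u^2(\partial_t+X)\Psi(\tau)\ge(2k-CN)\Psi'\ge(1-\zeta)\frac{mk}{2\tau}+2k\tau^{-9/8}-N^2-C\tau^{-2}.$$
The terms of order $1/\tau$ cancel. Using \eqref{eqn:mono} and $N^2\le3(q^2+v^2+R^{-\gamma})$, we arrive at
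$$u^2S\le\Big((C-A)(q^2+v^2)+C(1+A)e^{-\gamma\tau}+C\tau^{-5/4}-2k\tau^{-9/8}\Big)g.$$
We fix $A\ge C$. Then $S\le0$ for $\tau_1$ large, and the claim is proved.

\medskip

Since $A$ is independent of $\delta$, and $|Q(q)|\le\delta$ for $\tau$ large, we can choose $\delta$ and $\tau_1$ so that also
\begin{equation}\label{eqn:f}
-\frac\eta2\le f\le\frac\eta2+\frac m4\log\frac{\tau_2}{\tau_1}.
\end{equation}
Let $\hat d(t)$ be the $\hat g(t)$-distance from $x$ to $y$. It is locally Lipschitz in $t$. At a time where it is differentiable, let $c$ be a unit speed minimizing $\hat g(t)$-geodesic from $x$ to $y$. Then
\begin{equation}\label{eqn:dhat}
\hat d\,'=\frac12\int_c\partial_t\hat g(c',c')\le C_1\hat d-\int_c\hat g(\hat\nabla_{c'}X,c')\le C_1\hat d+|X|_{\hat g}(x,t)+|X|_{\hat g}(y,t).
\end{equation}
The field $X$ is supported in $\{q\le\delta/2,\ \tau\ge\tau_2\}$, and $|X|_{\hat g}\le C\sqrt R$. Consider the maximal subintervals of $[s,t]$ on which $\tau(x,\cdot)\ge\tau_1-1$. By \eqref{eqn:deriv}, at most $1+C_1(t-s)$ of them contain a time with $\tau\ge\tau_1$. Applying Lemma \ref{lemma worldline} to each of these, we get
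$$\int_s^t|X|_{\hat g}(x,t')\,dt'\le C\big(1+C_1(t-s)\big)e^{-\tau_2/2},$$
and the same bound holds at $y$. Integrating \eqref{eqn:dhat} gives $\hat d(t)\le e^{2C_1(t-s)}(\hat d(s)+Ce^{-\tau_2/2})$. For $\tau_1$ large we have $Ce^{-\tau_2/2}\le e^{-\tau_2/3}$, and \eqref{eqn:distance} follows from \eqref{eqn:f}.
\end{proof}

\begin{proof}[Proof of items \ref{item 1}--\ref{item 4} of Theorem \ref{thm:main}]
Suppose first that (N) holds.

\medskip

\noindent$\bullet$ {\bf The modulus of continuity.} Take $\eta=\frac12$ and $\tau_2=\max\{\tau_1,-3\log d_s(x,y)\}$ in \eqref{eqn:distance}. Then $e^{-\tau_2/3}\le d_s(x,y)$, and item \ref{item 1} follows. In particular the $d_t$ are uniformly bounded and equicontinuous with respect to $d_0$.

\medskip

\noindent$\bullet$ {\bf Convergence of the distances.} Take $\tau_2=\tau_1$ in \eqref{eqn:distance}. Letting $t\to T^-$ and then $s\to T^-$, we obtain
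$$\limsup_{t\to T^-}d_t(x,y)\le e^\eta\Big(\liminf_{s\to T^-}d_s(x,y)+e^{-1/(3\eta)}\Big).$$
As $\eta$ is arbitrary, $d_t$ converges pointwise. By equicontinuity it converges uniformly.

\medskip

\noindent$\bullet$ {\bf The limit space.} By item \ref{item 2}, the distortion of the surjection $\pi:(M,d_t)\to(Z,d_T)$ tends to zero, which is Gromov-Hausdorff convergence. By item \ref{item 1}, $d_T\le C\mu(d_0)$. So $\pi$ is a continuous surjection from a compact space to a Hausdorff space, and hence a quotient map. If $d_T(x,y)=0$, minimizing $g(t)$-geodesics from $x$ to $y$ subconverge, in the Hausdorff distance of $(M,d_0)$, to a compact connected set containing $x$ and $y$. By item \ref{item 2}, $d_T(x,\cdot)$ vanishes on this set. So the fibers are connected.

\medskip

\noindent$\bullet$ {\bf The heat equation.} Since $(\partial_t-\Delta)|\nabla\Phi|^2=-2|\nabla^2\Phi|^2$, we have $|\nabla\Phi|_{g(t)}\le C$. Together with item \ref{item 1} this gives $|\Phi(x,t)-\Phi(y,t)|\le C\mu(d_0(x,y))$, in the same way as for K\"ahler potentials in \cite{G}. By \eqref{eqn:deriv} and Lemma \ref{lemma models}, the curvature is controlled on backward parabolic neighborhoods of size $c(1+R_+)^{-1/2}$. Interior estimates then give $|\partial_t\Phi|\le C(1+R_+)^{1/2}$ for $t$ near $T$.

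Let $\delta=\delta_1$ and let $\tau_1$ be large. Take $s<t$ so close to $T$ that $|d_t-d_s|\le e^{-\tau_1/2}$ and $t-s\le ce^{-\tau_1}$, with $c$ small. The set $\{q\ge\delta/4\}$ in the Bryant soliton is compact. So by (N), for each $x$ there is $x'$ with $d_t(x,x')\le Ce^{-\tau_1/2}$, and either $\tau(x',t)<\tau_1-1$ or $q(x',t)\le\delta/2$. If $\tau(x',\cdot)<\tau_1-1$ somewhere on $[s,t]$, then $\tau(x',\cdot)\le\tau_1$ on all of $[s,t]$ by \eqref{eqn:deriv}. Otherwise Lemma \ref{lemma worldline} applies with $J=I=[s,t]$. In both cases $|\Phi(x',t)-\Phi(x',s)|\le Ce^{-\tau_1/2}$. The gradient bound at the times $s$ and $t$ transfers this estimate to $x$. Since $\tau_1$ is arbitrary, $\Phi(\cdot,t)$ is uniformly Cauchy. The statement about kernels follows from the identity $\Phi(x,t)=\int\Phi(\cdot,s)\,d\nu_{x,t;s}$, in which $\Phi(\cdot,s)$ is any smooth function.

\medskip

It remains to treat the other alternative of Lemma \ref{lemma models}, where the flow acquires positive curvature. Then $\ric\ge-C$, so $e^{-Ct}d_t$ is nonincreasing, and items \ref{item 1}--\ref{item 3} follow. The flow shrinks to a point (\cite{H1,BS}), so the oscillation of $\Phi(\cdot,t)$ tends to zero. The maximum principle gives item \ref{item 4}.
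\end{proof}

\begin{remark}\label{rem:apriori}
Let $n=3$, and suppose that $g_0$ has $|\Rm|\le1$ and injectivity radius at least $1$. Then the constant in item \ref{item 1} depends only on an upper bound for $T$. To see this, stop each such flow at the first time when $\ric\ge0$, after which distances do not increase. The constants in \cite[Theorem 12.1]{P} are uniform for this family. So {\rm(N)} holds for sequences of points taken from different stopped flows, and the proofs of Lemmas \ref{lemma key}--\ref{lemma distance} apply to the whole family at once.
\end{remark}

We finish by showing that $\mu$ is optimal. The example is a nondegenerate neckpinch, like those of \cite{AK}. Let $M=(\mathbb R/2\pi\mathbb Z)\times S^m$ and
$$g_0=d\theta^2+(1-\ep\cos\theta)^2g_{S^m}.$$
For small $\ep>0$ this metric has $R>0$, so $T<\infty$. It has positive isotropic curvature if $n\ge4$, and $\pi_1(M)$ has no torsion, so our hypotheses hold. Since $M$ admits no metric with $\ric>0$, the flow satisfies (N). Fix $p\in S^m$, and put $x_0=(0,p)$ and $y_t=((T-t)^2,p)$.

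\begin{lemma}\label{lemma sharp}
For $t$ near $T$ we have $d_t(x_0,y_t)\ge c\,\mu(d_0(x_0,y_t))$.
\end{lemma}

\begin{proof}
The solution has the form $d\ell^2+u^2g_{S^m}$ and is even in $\theta$. We measure $\ell$ from $\theta=0$, and write $v=u_\ell$ and $a=uu_{\ell\ell}$ on all of $M$. By \eqref{eqn:warped} and the maximum principle, $0<v<1$ for $0<\theta<\pi$. So $u$ is least at $x_0$, and $a(x_0,t)>0$ by the Hopf lemma. The length of the circle has time derivative $m\int u^{-2}v^2d\ell\ge0$.

Suppose $u$ were bounded below. Then the planes tangent to the spheres would have bounded curvature, and a blow-up limit would have both $\ric>0$ and a flat $2$-plane at its base point. This is excluded by (N). So the curvature at $x_0$ is unbounded, and $R(x_0,t)\to\infty$ by \eqref{eqn:deriv}. As $\ric(\partial_\ell,\partial_\ell)<0$ at $x_0$, all limits based there are cylindrical with $e=\partial_\ell$. Hence $u^2=(2k+o(1))(T-t)$ and $a=o(1)$, uniformly on each region $\ell^2\le C(T-t)$. On such a region $(T-t)\partial_t\ell=o(1)\ell$.

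Next we bound $a(x_0,t)$ from below. Let $\eta=\gamma/2$, $\eta'=\eta/200$ and $\omega=\eta'\ell^2/(T-t)$. On $\{\ell\ge0,\ \omega\le1\}$ consider $W=(T-t)^\eta\ell(1-\omega)^2$. We compute
\begin{multline*}
\frac{(T-t)^{1-\eta}}{\ell}\Big(\partial_t-\partial_\ell^2-(k-3)\frac a{u^2}\Big)W\\
=-(\eta+o(1))(1-\omega)^2-(2+o(1))\,\omega(1-\omega)+\eta'(12-20\omega).
\end{multline*}
This is nonpositive for $t$ near $T$, as one sees by treating $\omega\le\frac35$ and $\omega\ge\frac35$ separately. The function $W$ vanishes on the lateral boundary. Comparison with the equation for $uv$ in \eqref{eqn:warped} gives $uv\ge cW$, and so $a(x_0,t)\ge c(T-t)^{\gamma/2}$.

Since $v(x_0,t)=0$, we conclude that $q<0$ and $N\le C|q|$ at $x_0$. By \eqref{eqn:ODE}, $\frac d{d\tau}(-1/q)=2+O(|q|^{1/2})$ there. As $q\to0$, this gives first $-1/q\sim2\tau$, and then $q=-\frac1{2\tau}+O(\tau^{-3/2})$. Therefore
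$$\frac d{d\tau}\log|\partial_\theta|_{g(t)}=-\frac{qR}{\partial_t\tau}=\frac m{4\tau}+O(\tau^{-3/2})\quad\text{at }x_0,$$
and $|\partial_\theta|_{g(t)}(x_0)\ge c\,|\log(T-t)|^{m/4}$.

The $\theta$-segment from $x_0$ to $y_t$ is minimizing at all times. By item \ref{item 1}, its length at each time $t'\le t$ is at most $(T-t)^{3/2}$, if $t$ is near $T$. On this segment $|\nabla\ric|\le C(T-t')^{-3/2}$, so $\ric(\partial_\ell,\partial_\ell)$ differs from its value at $x_0$ by at most $C$. Integrating in $t'$, we see that $|\partial_\theta|_{g(t)}\ge c\,|\log(T-t)|^{m/4}$ on the whole segment. Since $d_0(x_0,y_t)=(T-t)^2$, the lemma follows, and the proof of Theorem \ref{thm:main} is complete.
\end{proof}

\end{document}
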